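\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb,enumerate}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theorem*}{Theorem}
\newtheorem*{definition*}{Definition}
\def\Z{\mathbb Z}
\def\E{\mathbb E}
\def\D{\mathbb D}
\def\F{\mathbb F}
\def\eps{\varepsilon}

\title[Rough maximal functions of superpolynomial growth]{Weak type (1,1) estimates for discrete rough maximal functions of superpolynomial growth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
For $1<\alpha<6/5$ we construct a sequence of integers which interlaces $\exp((\log n)^\alpha)$ and whose maximal function is of weak type $(1,1)$. The pointwise ergodic theorem holds along it in $L^1$. We show that no such sequence exists for $\alpha>2$. The main tool is a small family of approximate groups, most of which expand any given sparse set of integers almost as much as possible.
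\end{abstract}
\maketitle

\section{Introduction}
Fix $\alpha>1$ and let
\[
\Psi(t)=\exp\big((\log t)^\alpha\big),\qquad I_n=[\Psi(n),\Psi(n+1))\cap\Z .
\]
We study increasing sequences of positive integers such that
\begin{equation}\label{inter}
a_n\in I_n\quad\text{for all large }n,
\end{equation}
and their maximal functions
\[
A^*f(x)=\sup_{N\ge1}\frac1N\sum_{n\le N}|f(x-a_n)|,\qquad x\in\Z .
\]
A sequence is called \emph{$L^p$-good} if the averages $\frac1N\sum_{n\le N}f(T^{a_n}x)$ converge almost everywhere for every invertible measure preserving transformation $T$ of a probability space and every $f\in L^p$. By \cite{S} and \cite{Co}, the maximal function of an $L^1$-good sequence is of weak type $(1,1)$.

For $p>1$ good sequences can grow much faster than polynomials \cite{B}, \cite{JLW}. For $p=1$ there are very sparse good sequences made of long runs of consecutive integers \cite{BL}, but Rosenblatt and Wierdl \cite{RW} conjectured that the gaps of an $L^1$-good sequence cannot tend to infinity. This was disproved by Buczolich \cite{Bu}, and by Urban and Zienkiewicz \cite{UZ}, who treated $[n^c]$ for $1<c<1.001$. As far as we know, the fastest regular growth reached since then is given by the following result.

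\begin{theorem*}[Christ \cite{C2}]
For every integer $m\ge2$ there is a sequence with $a_n\asymp n^m$ whose maximal function is of weak type $(1,1)$.
\end{theorem*}

Daskalakis, Mirek and Wierdl \cite{DMW} recently proved that $[\Psi(n)]$ is $L^p$-good for $p>1$ and $1<\alpha<8/7$. They asked about $p=1$, and pointed out that a positive answer would refute the Rosenblatt--Wierdl conjecture beyond all polynomial rates. We obtain such a refutation by choosing the $n$-th term suitably inside $I_n$.

\begin{theorem}\label{main}
Let $1<\alpha<6/5$. There is a sequence satisfying \eqref{inter} which is $L^1$-good. Its maximal function is of weak type $(1,1)$, and its ergodic averages converge to the conditional expectation with respect to the invariant sets. If $\alpha>2$, no sequence satisfying \eqref{inter} is $L^1$-good.
\end{theorem}

\begin{corollary}\label{ratio}
An $L^1$-good sequence with
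\[
\frac{a_{n+1}}{a_n}\ge1+\frac{(\log n)^\beta}{n}\quad\text{for all large }n
\]
exists if $\beta<1/5$ and does not exist if $\beta>1$. In particular, the gaps of an $L^1$-good sequence can grow faster than every power of $n$.
\end{corollary}

Let us describe the surrounding results. The squares, the higher powers and the primes are not $L^1$-good \cite{BM}, \cite{L2}. The positive results descend from the $L^2$ method of Fefferman \cite{F} and Christ \cite{C1}. In \cite{UZ} this method is based on pointwise bounds for the convolution of the averaging measure with its reflection. Paluszy\'nski and Zienkiewicz \cite{PZ} refined those bounds to study inverses of truncated rough Hilbert transforms, and their paper was our starting point. The range for $[n^c]$ has been extended to $c<30/29$ in \cite{M} and to $c<7/6$ in \cite{KS}. Random sequences of growth $n^c$ are $L^1$-good for $c<2$ by \cite{L1} and for $c=2$ by \cite{BCK}. The proof in \cite{C2} relies on Weil's bound, with constants that depend on $m$. All these arguments are tied to polynomial growth.

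\section{Main Theorem}
We write $\|\cdot\|_p$ for the norm of $\ell^p(\Z)$, and $\tilde g(x)=g(-x)$. The constants $C,c>0$ may depend on $\alpha$. Put $L_k=\Psi(2^k)$ and
\[
\mu_k=2^{-k}\sum_{2^k\le n<2^{k+1}}\delta_{a_n},\qquad
\bar\mu_k=2^{-k}\sum_{2^k\le n<2^{k+1}}\frac{1_{I_n}}{|I_n|}.
\]
For large $k$ both are probability measures on $[L_k,L_{k+1})$. Theorem \ref{main} follows from the next two statements.

\begin{theorem}\label{pos}
Let $1<\alpha<6/5$. There is a sequence satisfying \eqref{inter} such that
\begin{gather}
\big|\{x:\sup_k\mu_k*|f|(x)>\lambda\}\big|\le C\lambda^{-1}\|f\|_1,\qquad\lambda>0,\label{weak}\\
\|\widehat{\mu_k}-\widehat{\bar\mu_k}\|_\infty\le Ck^{-10}\quad\text{for large }k.\label{four}
\end{gather}
\end{theorem}

\begin{theorem}\label{neg}
Let $(a_n)$ be an increasing sequence of positive integers with
\[
\frac n{\log n}\,\log\frac{a_{n+2}}{a_n}\longrightarrow\infty .
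\]
Then $A^*$ is not of weak type $(1,1)$.
\end{theorem}

{\bf Remarks:}
\newline (i) We do not settle the range $6/5\le\alpha\le2$. The exponent $6/5$ comes from the number of sets in Lemma \ref{key}.
\newline (ii) The construction is probabilistic, and Theorem \ref{pos} says nothing about the particular sequence $[\Psi(n)]$.
\newline (iii) Here is the idea of the proof. If the $a_n$ are chosen independently and uniformly in $I_n$, the Fourier estimate for $\mu_k-\bar\mu_k$ misses square root cancellation by a power of $k$. Each dyadic level of $f$ is then left uncontrolled at about $\log k$ scales. We instead draw the $a_n$ from a measure $\nu_k*\pi_k$. Here $\pi_k$ is uniform on an approximate group of size $2^d$, and $\nu_k$ is an average over about $d$ random sets of different dyadic sizes. Each level of $f$ now meets $d$ scales, at a cost of $(\log k)/d$ for each. The approximate groups change with $k$ in such a way that, on average, this cost is paid at only $d/\log k$ of these scales.

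\begin{proof}[Proof of Theorem \ref{main}]
The case $\alpha>2$ follows from Theorem \ref{neg}, because $a_{n+2}/a_n\ge\Psi(n+2)/\Psi(n+1)$. Let $\alpha<6/5$ and take the sequence from Theorem \ref{pos}. By \eqref{weak}, $A^*$ is of weak type $(1,1)$. By Calder\'on's transference principle \cite{Ca} it remains to prove convergence for bounded $f$.

Restricting $\mu_k-\bar\mu_k$ to an interval multiplies the supremum of its Fourier transform by at most $C\log L_{k+1}\le Ck^2$. Hence, for a fixed large $n_0$, \eqref{four} gives
\begin{equation}\label{partial}
\Big\|\Big(\frac1N\sum_{n\le N}\delta_{a_n}-m_N\Big)^{\wedge}\Big\|_\infty\le\frac C{(\log N)^8},\qquad m_N=\frac1N\sum_{n_0\le n\le N}\frac{1_{I_n}}{|I_n|}.
\end{equation}
The lengths $|I_n|$ increase for $n\ge n_0$. So, up to an error $O(1/N)$ in $\ell^1$, $m_N$ is a convex combination of uniform measures on intervals $[1,R]$, and the weight of each fixed $R$ tends to $0$. By Birkhoff's theorem the averages defined by $m_N$ converge almost everywhere to the conditional expectation.

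The bounds \eqref{partial} are square summable along $N=[(1+\delta)^i]$. By the spectral theorem the averages along $(a_n)$ have the same limit for these $N$. Since $f$ is bounded and $\delta>0$ is arbitrary, the full sequence converges.
\end{proof}

\begin{proof}[Proof of Corollary \ref{ratio}]
For $\beta>1$ apply Theorem \ref{neg}. For $0<\beta<1/5$ take the above sequence with $1+\beta<\alpha<6/5$. Toss a fair coin for every $n$. Put $\chi_n=1$ if coin $n$ shows heads and coin $n+1$ shows tails, and $\chi_n=0$ otherwise. Apply Hoeffding's inequality to the even and the odd $n$ separately, on a grid of $Na_N$ frequencies. It shows that almost surely
\[
\sup_\xi\Big|\sum_{n\le N}(\chi_n-\tfrac14)e^{2\pi ia_n\xi}\Big|=O(N^{2/3}).
\]
So the terms with $\chi_n=1$ form a subsequence of relative density $1/4$. It inherits the weak type estimate, and \eqref{partial} holds with $4\chi_n\delta_{a_n}$ in place of $\delta_{a_n}$. Hence it is $L^1$-good. It contains no two consecutive terms, which gives the bound for the ratios.
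\end{proof}

\section{Lemmas}
In this section and the next we fix
\[
1<\alpha<\tfrac65,\qquad\eps=\tfrac{6-5\alpha}7,\qquad\eta=\tfrac1{100}.
\]
We write $2P=P+P$.

\begin{lemma}\label{key}
For every large integer $K$ there are positive integers $Q,G,Y$ with
\[
Q\le K^{2-\alpha-2\eps},\qquad 2^{-\sqrt K}\le \frac G{L_K}\le K^{-30},\qquad K^{1-\eps}\le\log_2Y\le2K^{1-\eps},
\]
and sets $P_1,\dots,P_Q\subset[0,G)$, each of $Y$ integers, with the following properties.
\begin{enumerate}[(i)]
\item $|2P_i-2P_i|\le Y^{1+\eta}$.
\item An interval of at most $2^{-K/2}G$ integers contains at most $Y^\eta$ points of $P_i$.
\item Suppose that a finite set $E\subset\Z$ has at most $2^{-K/2}G$ points in every interval of $G$ integers. Then there are $E_i\subset E$ such that
\[
\sup_z|E_i\cap(z-P_i)|\le Y^\eta,\qquad\frac1Q\sum_{i=1}^Q|E\setminus E_i|\le\frac{|E|}{\log K}.
\]
\end{enumerate}
\end{lemma}

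Section 4 is devoted to this lemma. Here we use it to prove Theorem \ref{pos}.

Starting from a large $K_0$, divide the integers $k\ge K_0$ into consecutive \emph{periods} $[K,K+Q)$, where $Q=Q(K)$ is given by Lemma \ref{key}. To $k$ in this period we attach $G$, $Y$, $d=\log_2Y$, $P=P_{k-K+1}$, and
\[
\pi_k=Y^{-1}1_P,\qquad\pi_k'=Y^{-1}1_{2P},\qquad L=\lceil L_{K+Q}\rceil.
\]
We have $\log(L/G)\le CQK^{\alpha-1}+\sqrt K=o(d)$, and $d=o(K)$. Therefore
\begin{equation}\label{sizes}
L\le Y^\eta G,\qquad|I_n|\le Ck2^{-k}L\le2^{-K/2}G\quad(2^k\le n<2^{k+1}).
\end{equation}
Note also that $\|\pi_k'\|_1\le Y^\eta$ and $\bar\mu_k\le C/L_k$, and that $Y^{-\eta}$ is summable in $k$.

Call $n\in[2^k,2^{k+1})$ \emph{regular} if $I_n\subset[L_k+G,\infty)$. Only $O(2^kk^{-10})$ indices are not regular. The logarithm of $\Psi'$ is a Lipschitz function of $\log\Psi$, so
\begin{equation}\label{smooth}
\bar\mu_k*\pi_k=(1+O(k^{-10}))\,\bar\mu_k\quad\text{on $I_n$, for regular $n$}.
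\end{equation}
In particular $\|\bar\mu_k*\pi_k-\bar\mu_k\|_1\le Ck^{-10}$.

Let $J$ be the set of integers in $[k-\frac34d,\,k-\frac34d+\eta d]$. For $j\in J$ choose $2^j$ points independently with distribution $\bar\mu_k$, and let $\beta_j$ be their empirical probability measure. Put
\[
\nu_k=\frac1{|J|}\sum_{j\in J}\beta_j=\sum_{b\in B}w_b\delta_b .
\]
Here $B$ lists all the chosen points, with repetitions kept distinct, and
\begin{equation}\label{weights}
2^{-k}Y^{3/4-2\eta}\le w_b\le2^{-k}Y^{3/4},\qquad|B|\le2^{k+1}Y^{-3/4+\eta}.
\end{equation}

\begin{lemma}\label{offsets}
The points can be chosen so that $\|\widehat{\beta_j}-\widehat{\bar\mu_k}\|_\infty\le k2^{-j/2}$ for all $j\in J$, and $\nu_k*\pi_k(I_n)=2^{-k}(1+O(k^{-10}))$ for all regular $n$.
\end{lemma}
\begin{proof}
At a given frequency, $|\widehat{\beta_j}-\widehat{\bar\mu_k}|$ exceeds $\frac12k2^{-j/2}$ with probability at most $Ce^{-ck^2}$. It suffices to test $O(L_{k+1}^2)=e^{o(k^2)}$ equally spaced frequencies.

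By Lemma \ref{key}(ii), \eqref{sizes} and \eqref{weights}, the number $\nu_k*\pi_k(I_n)$ is a sum of independent terms in $[0,2^{-k}Y^{-1/5}]$. Its mean is given by \eqref{smooth}. By Bernstein's inequality, a relative deviation $k^{-10}$ has probability at most $2\exp(-ck^{-20}Y^{1/5})=o(2^{-k})$.
\end{proof}

We fix such a choice. Then
\begin{equation}\label{nufour}
\|\widehat{\nu_k}-\widehat{\bar\mu_k}\|_\infty^2\le k^22^{-k}Y^{3/4}.
\end{equation}

\begin{lemma}\label{mix}
For every $g\ge0$,
\[
\big|\{x:(\nu_k-\bar\mu_k)*g(x)>1\}\big|\le C\,\frac{\log k}d\,\|g\|_1 .
\]
\end{lemma}
\begin{proof}
For $j\in J$ write $g=g_j^1+g_j^2+g_j^3$, according as $g\le2^jk^{-4}$, $2^jk^{-4}<g\le2^jk^2$ or $g>2^jk^2$. Let
\[
T^i=\frac1{|J|}\sum_{j\in J}(\beta_j-\bar\mu_k)*g_j^i .
\]
Lemma \ref{offsets} gives $\|T^1\|_2^2\le k^{-2}\|g\|_1$. Each point lies in the support of $O(\log k)$ of the $g_j^2$, so $\|T^2\|_1\le C|J|^{-1}\log k\,\|g\|_1$. Finally, $T^3\le0$ outside the supports of the functions $\beta_j*g_j^3$. These have at most $|J|k^{-2}\|g\|_1$ points in total. Since $|J|\asymp d\le k$, Chebyshev's inequality finishes the proof.
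\end{proof}

We now choose the sequence. The next estimate is a version, relative to the translates of $P$, of the autocorrelation bounds used in \cite{UZ} and \cite{L1}.

\begin{lemma}\label{sample}
One can choose $a_n\in I_n$, $2^k\le n<2^{k+1}$, so that
\begin{equation}\label{dec}
\mu_k=\bar\mu_k+(\nu_k-\bar\mu_k)*\pi_k+\sigma_k+e_k,
\end{equation}
where $\|e_k\|_1+\|\widehat{\sigma_k}\|_\infty\le Ck^{-10}$, $\sigma_k$ is supported in $B+P$, and for $g\ge0$
\begin{equation}\label{quad}
\|\sigma_k*g\|_2^2\le2^{2-k}\|g\|_2^2+Y^{-1/5}\|\nu_k*\pi_k'*g\|_2^2 .
\end{equation}
\end{lemma}
\begin{proof}
For regular $n$ let $\Omega_n=\{(b,v)\in B\times P:b+v\in I_n\}$. These sets are disjoint. Independently for each such $n$, select one pair $(b,v)\in\Omega_n$ with probability
\[
q(b,v)=\frac{w_b/Y}{\nu_k*\pi_k(I_n)}\le2Y^{-1/4},
\]
and put $a_n=b+v$. For the other $n$ take any $a_n\in I_n$. Let
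\[
\sigma_k=2^{-k}\sum_{n\text{ regular}}(\delta_{a_n}-\E\,\delta_{a_n}).
\]
By Lemma \ref{offsets} and \eqref{smooth}, the remainder $e_k$ defined by \eqref{dec} satisfies $\|e_k\|_1\le Ck^{-10}$.

Expand $\sigma_k*\tilde\sigma_k$ as a sum over pairs $n,n'$. The terms with $n=n'$ have total $\ell^1$ norm at most $2^{2-k}$. Let $\xi(\omega)=1_{\{\omega\text{ is selected}\}}-q(\omega)$. The other terms add up to
\begin{equation}\label{off}
2^{-2k}\sum_{b,b'\in B}\ \sum_{z\in P-P}T(b,b',z)\,\delta_{b-b'+z}.
\end{equation}
Here $T(b,b',z)$ is the sum of $\xi(b,v)\xi(b',v')$ over those $v,v'$ for which $v-v'=z$ and the two pairs lie in different sets $\Omega_n$.

Fix $b,b',z$ and reveal the selections in order. Then $T=T(b,b',z)$ is a sum of martingale differences $\sum_{\omega\in\Omega_n}c(\omega)\xi(\omega)$. Each $c(\omega)$ is a sum of at most two earlier values of $\xi$, and each such value occurs in at most two coefficients. So the differences are bounded by $4$, and the sum $V$ of their conditional variances satisfies
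\[
V\le CY^{-1/4}\sum_{v}\big(|\xi(b,v)|+|\xi(b',v)|\big).
\]
By Chernoff's inequality, with probability $1-o(1)$ no $b$ is selected more than $4Y^{3/4}$ times. Then $V\le CY^{1/2}$ for all $b,b',z$. Freedman's inequality \cite{Fr} states that
\[
\mathbb P(|T|\ge t,\ V\le v_0)\le2\exp\big(-t^2/(2v_0+8t)\big).
\]
There are at most $2^{2k}Y^2$ triples $b,b',z$. Hence for some outcome $|T|\le Y^{1/4+\eta}$ for all of them.

Every element of $P-P$ is a difference of two elements of $2P$ in at least $Y$ ways, so $1_{P-P}\le Y\pi_k'*\tilde\pi_k'$. By \eqref{weights}, the absolute value of \eqref{off} is therefore at most
\[
Y^{-1/4+5\eta}\,\nu_k*\tilde\nu_k*\pi_k'*\tilde\pi_k'.
\]
This proves \eqref{quad}. It also gives $\|\widehat{\sigma_k}\|_\infty^2\le2^{2-k}+Y^{-1/5+2\eta}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{pos}]
Let $a_n=n$ for $n<2^{K_0}$, and take the other terms from Lemma \ref{sample}. Estimate \eqref{four} follows from \eqref{nufour} and \eqref{dec}. For \eqref{weak} it suffices to show, for finitely supported $f\ge0$, that $\sup_{k\ge K_0}\mu_k*f\le C$ outside a set of $C\|f\|_1$ points.

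Let $\mathcal M$ be the centered Hardy--Littlewood operator. As in \cite{UZ} and \cite{C2}, we discard the set
\[
\{\mathcal Mf>1\}\cup\bigcup_k\big(\{f>2^k\}+\operatorname{supp}\mu_k\big),
\]
which has at most $C\|f\|_1$ points. For each period let
\[
F=\Big\{x:\sum_{|y-x|\le L}f(y)\le5L\Big\},
\]
and for $k$ in the period let $f_k=f1_{F\cap\{f\le2^k\}}$. If $x\notin F$, then $\mathcal Mf>1$ on $[x-L,x+L]$. Hence $\mu_k*f=\mu_k*f_k$ outside the discarded set. Moreover, $f1_F$ has mass at most $5L$ on every interval of length $L$. By \eqref{sizes},
\begin{equation}\label{sup}
\|\bar\mu_k*f_k\|_\infty\le CL/L_k\le CY^\eta .
\end{equation}

We bound from above the convolutions of $f_k$ with the four terms of \eqref{dec}. Since $\bar\mu_k$ has a decreasing majorant on $[0,\infty)$ of mass $O(1)$, we have $\bar\mu_k*f_k\le C\mathcal Mf$. Also $\sum_k\|e_k*f_k\|_1\le C\|f\|_1$. Two terms remain.

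\smallskip
\emph{The term $\sigma_k$.} Let $h=2^kY^{-3/4+3\eta}$. Start with $f_k$. As long as the current function has mass greater than $hY$ on some set $z-2P$, remove its restriction to that set. We obtain $f_k=g+g'$, where $\pi_k'*g\le h$ and $g'$ is supported in at most $\|f\|_1/(hY)$ sets $z-2P$. The support of $\sigma_k*g'$ has at most
\[
\frac{\|f\|_1}{hY}\,|B|\,|P-2P|\le2Y^{-\eta}\|f\|_1
\]
points, and we discard it for every $k$. By \eqref{nufour} and \eqref{sup},
\begin{align*}
\|\nu_k*\pi_k'*g\|_2^2&\le2\|\bar\mu_k*\pi_k'*g\|_2^2+2k^22^{-k}Y^{3/4}\|\pi_k'*g\|_2^2\\
&\le C(Y^{3\eta}+k^2Y^{4\eta})\|f\|_1 .
\end{align*}
So \eqref{quad} gives
\[
\|\sigma_k*g\|_2^2\le2^{2-k}\|f1_{\{f\le2^k\}}\|_2^2+CY^{-\eta}\|f\|_1 .
\]
The sum over $k$ is at most $C\|f\|_1$, and Chebyshev's inequality applies.

\smallskip
\emph{The term $(\nu_k-\bar\mu_k)*\pi_k$.} Fix a period. For $K-d<j<K+Q$ let $E^j=F\cap\{2^{j-1}<f\le2^j\}$. This set has at most $10L2^{-j}\le2^{-K/2}G$ points in any interval of $G$ integers. Let $E^j_k\subset E^j$ be the subset which Lemma \ref{key}(iii) provides for the set $P$ attached to $k$. Write $f_k=f_k'+f_k''$, where $f_k''$ is the restriction of $f$ to
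\[
\bigcup_{k-d<j\le k}(E^j\setminus E_k^j).
\]
Then
\[
\pi_k*f_k'\le2^kY^{-1}+\sum_{j\le k}2^jY^{\eta-1}\le3\cdot2^kY^{\eta-1}.
\]
By \eqref{nufour}, $\|(\nu_k-\bar\mu_k)*\pi_k*f_k'\|_2^2\le3k^2Y^{\eta-1/4}\|f\|_1$, which is summable in $k$.

We apply Lemma \ref{mix} to $\pi_k*f_k''$. By Lemma \ref{key}(iii), the resulting exceptional sets have total size at most
\[
C\sum_k\frac{\log k}d\|f_k''\|_1\le C\sum_j2^j\,\big|\{2^{j-1}<f\le2^j\}\big|\sum_{\substack{\text{periods with}\\K-d<j<K+Q}}\frac Qd .
\]
In the inner sum $Q\le d\asymp j^{1-\eps}$, and the periods are disjoint intervals within distance $Cj^{1-\eps}$ of $j$. So the inner sum is bounded, and the total is at most $C\|f\|_1$.
\end{proof}

\section{Proof of Lemma \ref{key}.}
We shall cut $[0,G)$ into cells in several ways, so that a sparse set is much sparser in a typical cell, and then repeat this inside the cells. Iterations of this kind are used to build condensers in theoretical computer science, see \cite{BKSSW} and, for linear maps over $\F_2$, \cite{LZ}. Mixing coordinates by a few shifts appears for subspaces in \cite{DS}. We need a statement about the integers which holds for almost all members of the family, and we prove it directly.

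Let $\ell=\log K$ and fix a prime $p\in[\ell^4,2\ell^4]$. Let $\D_n=\{0,\dots,p^n-1\}$. Digits are in base $p$ and are numbered from the least significant one, starting at $0$. All lengths $n,n',m$ below lie in $[K^{1/2},K^2]$. Densities and norms $\|\cdot\|$ on $\F_p^s$ refer to the uniform probability measure. Conditional densities given null events are set equal to $1$. Families may contain repetitions, and a random member of a family is chosen uniformly.

\begin{definition*}
A \emph{splitting of type $(n,n',R)$} is a collection of injections $w_c:\D_{n'}\to\D_n$ with two properties. Their images, called \emph{cells}, partition $\D_n$. For each $t\in\Z$, the expression
\[
w_c(y_1)-w_c(y_2)+w_{c'}(y_3)-w_{c'}(y_4)
\]
takes at most $R$ values as $c,c',y_i$ vary subject to $y_1-y_2+y_3-y_4=t$.

A family of such splittings \emph{raises $\rho$ to $\rho'$ with error $\delta$} if the following holds whenever $E\subset\D_n$ and $|E|\le p^{(1-\rho)n}$. For each splitting there is $E'\subset E$ with at most $p^{(1-\rho')n'}$ points in every cell, and the average of $|E\setminus E'|$ over the family is at most $\delta|E|$.
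\end{definition*}

Splittings of types $(n,n',R)$ and $(n',n'',R')$ compose to one of type $(n,n'',RR')$. Suppose one family raises $\rho$ to $\rho'$ and a second raises $\rho'$ to $\rho''$. Applying the second to the sets $w_c^{-1}(E')$, we see that the family of all compositions raises $\rho$ to $\rho''$, and that the errors add.

We use splittings of the following form. Take at most $M$ disjoint \emph{windows} of digit positions $[z_u,z_u+m)\subset[n',n)$, \emph{shifts} $0\le s_u\le n'-m$, and \emph{slopes} $\lambda_u\in\{0,\dots,p-1\}$. Let $c\in\D_n$ be divisible by $p^{n'}$. We obtain $w_c(y)$ from $c+y$ by adding, for each $u$, the number $\lambda_u[y/p^{s_u}]$ modulo $p^m$ to the number written in the $u$-th window.

This is a splitting of type $(n,n',C^M)$. Indeed, the $u$-th window contributes to the expression in the definition $p^{z_u}$ times an integer of size at most $2p^m$. That integer is congruent modulo $p^m$ to $\lambda_u([t/p^{s_u}]+O(1))$.

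For $0\le a<n'$, the $a$-th \emph{piece} of $x\in\D_n$ consists of digit $a$ and of the digits $z_u+a-s_u$ for those $u$ with $0\le a-s_u<m$. The \emph{past} of this piece consists of the earlier pieces and of the digits which belong to no piece. Fix $c$ and the digits $y_0,\dots,y_{a-1}$ of $y$. Then the past of the $a$-th piece of $w_c(y)$ is fixed. As $y_a$ varies, the piece runs over a line in a vector space over $\F_p$, with direction $v_a=(1,(\lambda_u)_u)$.

\begin{lemma}\label{count}
Let $\Phi_a(x)\ge0$ depend only on the $a$-th piece of $x$ and its past. Let $\bar\Phi_a(x)$ be its average over the line through that piece in the direction $v_a$. Then every cell contains at most $p^{n'}e^{-\Gamma}$ points with $\prod_a(\Phi_a/\bar\Phi_a)\ge e^\Gamma$. Here $0/0=0$.
\end{lemma}
\begin{proof}
Average the product at $w_c(y)$ over $y_{n'-1},\dots,y_0$, in this order. The result is at most $1$.
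\end{proof}

We need two standard martingale inequalities for likelihood ratios. For a density $\phi$ put
\[
H(\phi)=\|\sqrt\phi-1\|^2=2-2{\textstyle\int}\sqrt\phi\in[0,2].
\]
This is a convex function of $\phi$.

\begin{lemma}\label{hell}
Let $X_i$ be finitely many random variables with values in finite sets, adapted to a filtration $(\mathcal F_i)$. Let $\phi_i$ be the conditional density of $X_i$ given $\mathcal F_{i-1}$. Let $\psi_i$ be an $\mathcal F_{i-1}$-measurable density which is positive where $\phi_i$ is. Then, for $\Lambda\ge1$,
\begin{gather}
\E\exp\Big(\frac12\sum_i\|\sqrt{\phi_i}-\sqrt{\psi_i}\|^2-\frac12\sum_i\log\frac{\phi_i}{\psi_i}(X_i)\Big)\le1,\label{ha}\\
\E\exp\Big(\frac1\Lambda\sum_i\min(\log\phi_i(X_i),\Lambda)-25\sum_iH(\phi_i)\Big)\le1.\label{hb}
\end{gather}
\end{lemma}
\begin{proof}
By successive conditioning it suffices to treat one variable. Then \eqref{ha} follows from $\int\sqrt{\phi\psi}=1-\frac12\|\sqrt\phi-\sqrt\psi\|^2$. For \eqref{hb} put $t=1/\Lambda$ and integrate the inequality
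\[
\phi\min(\phi^t,e)\le1+(1+t)(\phi-1)+25(\sqrt\phi-1)^2 .
\]
For $\phi\le16$ it follows from $\phi^t\le1+t(\phi-1)$. For $\phi>16$ the last term exceeds $e\phi$.
\end{proof}

A family of elements $z\in\Z/m\Z$ has \emph{bias} $\gamma$ if $|\E\,e^{2\pi ijz/m}|\le\gamma$ for all $j\not\equiv0$. By Hoeffding's inequality, random sampling gives such a family of any size exceeding $C\ell\gamma^{-2}$, as in \cite{AR}.

\begin{lemma}\label{shifts}
Let $r\ge2$, $2\le M\le K$ and $0<\gamma\le1/M$. There is a family $\mathcal S$ of vectors $(s_u)\in(\Z/m\Z)^M$ with the following property. If $h_u:\Z/m\Z\to[0,2]$ and $\sum_jh_u(j)\le W$ for every $u$, then
\[
\E_s\sum_{a}\ \sum_{u_1,\dots,u_r\text{ distinct}}\ \prod_{i=1}^rh_{u_i}(a-s_{u_i})\le C_rM^rW\Big(\frac Wm+\gamma\Big)^{r-1}.
\]
One can take $|\mathcal S|\le(CM\ell\gamma^{-2r})^r$, and $|\mathcal S|\le C\ell M^{-1}\gamma^{-2}$ if $r=2$.
\end{lemma}
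\begin{proof}
Let $r=2$, and take $N$ independent uniform vectors $s$. For $j\not\equiv0$ the vector $v=(e^{2\pi ijs_u/m})_u$ satisfies $\E\,vv^*=\mathrm{Id}$ and $|v|^2=M$. By the matrix Chernoff inequality \cite{T}, for $\delta\le1$ the empirical mean of $vv^*$ differs from $\mathrm{Id}$ by more than $\delta$ in operator norm with probability at most $2Me^{-c\delta^2N/M}$. Take $\delta=M\gamma$ and $N=[C\ell M^{-1}\gamma^{-2}]$. Then some outcome works for all $j\not\equiv0$. By Plancherel's formula the sum in the lemma is at most
\[
M^2W^2/m+M\gamma\sum_{u,j}h_u(j)^2\le M^2W(W/m+2\gamma).
\]

For general $r$ take a family of bias $\gamma^r$, indexed by a finite field with at least $M$ and at most $CM\ell\gamma^{-2r}$ elements. Evaluating a random polynomial of degree less than $r$ at $M$ points of the field gives $r$-wise independent members $s_u$ of this family. By Plancherel's formula,
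\[
\E\,h_u(a-s_u)\le W/m+|g_u(a)|,\qquad|g_u|\le2,\qquad\sum_ag_u(a)^2\le2\gamma^{2r}W .
\]
By independence and H\"older's inequality, each $r$-tuple contributes at most $C_r(m(W/m)^r+\gamma^{2r}W)$.
\end{proof}

The next lemma is the basic step of the iteration.

\begin{lemma}\label{step}
Let $r\in\{2,30\}$, $n=Mm$ and $K^{-1/4}\le\rho\le1$. Suppose that $4\le M\le\ell^C$, $\gamma\ge\ell^{-C}$ and $M^r\gamma^{r-1}\le\ell^{-4}$. Let $\mathcal S$ be given by Lemma \ref{shifts}, and put $\tau=\log(\ell^4/(\rho\gamma))$. Then there is a family of $|\mathcal S|Mp^2$ splittings of type $(n,2m,C^M)$ which raises $\rho$ to $c\tau^{-3}\min(M\rho,\gamma)$ with error $\ell^{-3}$.
\end{lemma}
\begin{proof}
Divide the digits into \emph{words} $[um,(u+1)m)$, $0\le u<M$. Take $n'=2m$ and use the words with $u\ge2$ as windows. Their shifts $s_u\in[0,m)$ come from $\mathcal S$, with two coordinates ignored. We set $s_0=0$ and $s_1=m$. Then, for every $u$, digit $j$ of word $u$ belongs to piece $j+s_u$.

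The slopes are taken independently of the shifts, from a family of $Mp^2$ vectors in $\F_p^{M-2}$. We require that every affine hyperplane contain at most the proportion $2/p$ of these vectors. Such a family exists by Chernoff's inequality, since there are at most $p^{M-1}$ hyperplanes.

Let $X$ be uniform on $E$, and let $\Delta=\log(p^n/|E|)$. Then $\Delta\ge\rho n\ge K^{1/4}$. For given shifts let $\phi_a$ be the conditional density of the $a$-th piece of $X$ given its past. We have
\begin{equation}\label{total}
\sum_{a<2m}\log\phi_a(X)=\Delta .
\end{equation}
We first show that this sum is not concentrated on a few pieces.

\smallskip
\emph{Weights which do not depend on the shifts.} Let $\theta_{u,j}$ be the conditional density of digit $j$ of word $u$, given the lower digits of this word and all the other words. Put $h_u(j)=H(\theta_{u,j})$.

The product $\prod_j\theta_{u,j}(X)$ equals $p^m$ divided by the number of points of $E$ which agree with $X$ outside word $u$. Its mean is therefore at most $e^\Delta$. By Markov's inequality and \eqref{ha} with $\psi_i=1$,
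\begin{equation}\label{mass}
\sum_jh_u(j)\le3\Delta\quad\text{for all }u,
\end{equation}
except on an event of probability at most $2Me^{-\Delta/2}$.

Let $\Sigma_a=\sum_uh_u(a-s_u)$, where the sum is over the words which meet piece $a$. Put
\[
\Lambda_0=4r+2+\frac{3\Delta}{\gamma m}.
\]
Words $0$ and $1$ together contribute at most $2$ to $\Sigma_a$. So if $\Sigma_a>\Lambda_0$, the sum of $\prod_ih_{u_i}(a-s_{u_i})$ over distinct $u_1,\dots,u_r\ge2$ is at least $(\Sigma_a/4)^r\ge4^{-r}\Lambda_0^{r-1}\Sigma_a$. When \eqref{mass} holds, we extend the $h_u$ periodically and apply Lemma \ref{shifts}, noting that $3\Delta/m+\gamma\le\gamma\Lambda_0$. Otherwise we use $\sum_a\Sigma_a\le2n$. This gives
\begin{equation}\label{excess}
\E_{X,s}\sum_a(\Sigma_a-\Lambda_0)_+\le CM^r\gamma^{r-1}\Delta+4nMe^{-\Delta/2}\le C\ell^{-4}\Delta .
\end{equation}

\smallskip
\emph{Large terms in \eqref{total}.} Fix the shifts and $a$, and write $h_u=h_u(a-s_u)$. Reveal the digits of piece $a$ in increasing order of $u$. Let $\mathcal G_u$ be generated by the past and the digits revealed before that of word $u$. Let $\phi_{a,u}$ be the conditional density of this digit given $\mathcal G_u$. Then $\phi_{a,u}=\E(\theta_{u,a-s_u}|\mathcal G_u)$, so by convexity $H(\phi_{a,u})\le\E(h_u|\mathcal G_u)$.

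Write $h_u=h_u'+h_u''$ with nonnegative terms, where $\sum h_u'\le\Lambda_0$ and $\sum h_u''=(\Sigma_a-\Lambda_0)_+$. Put
\[
S'=\sum_u\E(h_u'|\mathcal G_u),\qquad S''=\sum_u\E(h_u''|\mathcal G_u).
\]
Given $\mathcal G_v$, the terms of $S'$ with $u\ge v$ have total conditional mean at most $\Lambda_0$. Expanding powers of $S'$ with ordered indices, we get the classical energy inequality $\E(S')^q\le q!\,\Lambda_0^q$. Hence $\E\exp(S'/(2\Lambda_0))\le2$.

Since $\phi_{a,u}\le p$, inequality \eqref{hb} with $\Lambda=\log p$ shows that
\[
\log\phi_a(X)\le(25S'+25S''+Z)\log p,\qquad\text{where }\E\,e^Z\le1 .
\]
From now on let $\Lambda=51\Lambda_0\tau\log p$. The two exponential bounds give
\[
\E(\log\phi_a(X)-\Lambda)_+\le C\big(\E(\Sigma_a-\Lambda_0)_++\Lambda_0e^{-\tau}\big)\log p .
\]
Sum this over $a$ and average over the shifts. By \eqref{excess} and $m\Lambda_0\le C\Delta/(\rho\gamma)$, the result is at most $C\ell^{-4}\Delta\log p$. By \eqref{total} and Markov's inequality, with probability at least $1-C\ell^{-4}\log p$,
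\[
\sum_a\min(\log\phi_a(X),\Lambda)\ge\Delta/2 .
\]
Put $\Gamma=\Delta/(800\Lambda)$. Since $\log p\le2\tau$,
\begin{equation}\label{gain}
\frac\Gamma{2m\log p}\ge c\tau^{-3}\min(M\rho,\gamma).
\end{equation}
In particular $\Gamma\ge\ell$. By \eqref{hb}, outside a further event of probability at most $e^{-\Gamma}$, we have $\sum_aH(\phi_a)\ge8\Gamma$.

\smallskip
\emph{Passing to the lines.} Let $V_a=1-(\int\sqrt{\phi_a})^2$. Then $V_a\ge H(\phi_a)/2$, and $V_a$ is the sum of the squared moduli of the Fourier coefficients of $\sqrt{\phi_a}$ at frequencies $\xi\ne0$. Let $V_a'$ be the part of this sum with $\xi\cdot v_a=0$. The function $\sqrt{\bar\phi_a}$ is constant on lines with direction $v_a$, so
\[
\big\|\sqrt{\phi_a}-{\textstyle\sqrt{\bar\phi_a}}\big\|^2\ge V_a-V_a'.
\]
For fixed $X$ and fixed shifts, the mean of $V_a'$ over the slopes is at most $2V_a/p$. Hence $\sum V_a'\le\frac12\sum V_a$ with probability at least $1-4/p$. Together with the previous step this gives
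\[
\sum_a\big\|\sqrt{\phi_a}-{\textstyle\sqrt{\bar\phi_a}}\big\|^2\ge2\Gamma .
\]
By \eqref{ha} with $\psi_a=\bar\phi_a$, outside one more event of probability at most $e^{-\Gamma/2}$,
\[
\prod_a(\phi_a/\bar\phi_a)(X)\ge e^\Gamma .
\]
Let $E'$ be the set of points of $E$ at which this holds. The exceptional probabilities add up to less than $\ell^{-3}$. Lemma \ref{count} and \eqref{gain} complete the proof.
\end{proof}

Lemma \ref{step} cannot bring $\rho$ close to $1$. For the last step we can afford completely independent windows and slopes.

\begin{lemma}\label{last}
Suppose $\ell^{10}m\le n\le\ell^Cm$. There is a family of $K^{o(1)}$ splittings of type $(n,m,C^\ell)$ which raises $\rho=\ell^{-1/4}$ to $1-1/\log p$ with error $\ell^{-3}$.
\end{lemma}
\begin{proof}
Let $M=[\ell^{3/5}]$ and $\gamma=(m/n)^2$. Choose $z_1,\dots,z_M$ independently from a family of $\ell^{O(1)}$ elements of $\Z/n\Z$ with bias $\gamma$. Choose the slopes uniformly in $\F_p^M$, and take $n'=m$ and all shifts equal to $0$. There are $\ell^{O(M)}=K^{o(1)}$ choices.

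An interval of at most $2m$ residues contains $z_u$ with probability at most $2m/n+C\gamma\log n\le3m/n$. So, except with probability at most $\ell^{-8}$, the windows and $[0,m)$ are pairwise disjoint modulo $n$. In the exceptional case we use no windows and take $E'=\emptyset$. Expectations below are restricted to the disjoint case.

Let $X$ be uniform on $E$, and let $\phi_j$ be the conditional density of digit $j$ given the lower digits. For a set $U$ of positions and $j\notin U$, let $\phi_j^U$ be the conditional density given only the lower digits outside $U$. Inside logarithms these densities are evaluated at $X$. The numbers $\kappa_j^U=\E\log(\phi_j/\phi_j^U)$ are nonnegative. The chain rule for entropy and Pinsker's inequality give
\begin{equation}\label{kl}
\sum_{j\notin U}\kappa_j^U\le|U|\log p,\qquad
\E\big(\log(\phi_j/\phi_j^U)\big)_+\le\kappa_j^U+(\kappa_j^U)^{1/2}.
\end{equation}

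Let $U(u)$ be the union of $[0,m)$ and all windows except the $u$-th, and put
\[
\Phi_a=\prod_{u=1}^M\phi^{U(u)}_{z_u+a},\qquad\zeta_a=\log(p\bar\Phi_a/\Phi_a)\ge0 .
\]
For a fixed past, $\Phi_a$ is a product density in the $M$ window digits of piece $a$, and it does not involve digit $a$. At each of the other $p-1$ points of the line, these $M$ digits are uniformly distributed as the slopes vary. So $\E_\lambda\bar\Phi_a\le\Phi_a/p+1$, and
\begin{equation}\label{zeta}
\E_\lambda\,\zeta_a\le\log(1+p/\Phi_a).
\end{equation}

Let $r_j=\max(\log\phi_j,-2\log p)$ and $R_a=\sum_ur_{z_u+a}$. As $\E\,\phi_j(X)^{-1}\le1$, we have $\E(r_j-\log\phi_j)\le p^{-2}$. The position $z_u$ was chosen independently of $U(u)$, so the first part of \eqref{kl} gives
\[
\E\sum_{a<m}\kappa^{U(u)}_{z_u+a}\le\frac{3m}n\,Mm\log p .
\]
By the second part of \eqref{kl} and the Cauchy--Schwarz inequality,
\begin{equation}\label{err}
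\E\sum_{a<m}(R_a-\log\Phi_a)_+\le CMm\Big(\frac{Mm\log p}n\Big)^{1/2}+\frac{Mm}{p^2}\le C\ell^{-4}m .
\end{equation}

Now fix $X$. We have $|r_j|\le2\log p$ and $\sum_jr_j\ge\log(p^n/|E|)\ge\rho n\log p$. By Plancherel's formula, $\E_z\,r_{z+a}\ge\frac12\rho\log p$ for all but $16\gamma^2n/\rho^2\le\ell^{-10}m$ values of $a$. For every $a$ satisfying this inequality, Hoeffding's inequality gives $R_a\ge2\log p$ with probability at least $1-e^{-cM\rho^2}$. Here $M\rho^2\ge\frac12\ell^{1/10}$.

The function $t\mapsto\log(1+pe^{-t})$ is decreasing and $1$-Lipschitz. At $t=R_a$ it is always at most $3M\log p$, and it is at most $1/p$ if $R_a\ge2\log p$. So \eqref{zeta} and \eqref{err} give $\E\sum_a\zeta_a\le C\ell^{-4}m$.

Let $E'$ be the set of points of $E$ at which $\sum_a\zeta_a\le m$. On average it misses at most the proportion $C\ell^{-4}$ of $E$. By Lemma \ref{count} it has at most $e^m$ points in each cell.
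\end{proof}

\begin{proof}[Proof of Lemma \ref{key}]
Let $A=\lceil20/\eps\rceil$. We compose three stages:
\begin{enumerate}[(a)]
\item $t$ applications of Lemma \ref{step} with $r=2$, $M=2\lceil\ell^A\rceil$ and $\gamma=M^{-2}\ell^{-4}$;
\item $t'=21(2A+9)$ applications of Lemma \ref{step} with $r=30$, with $M'=2\lceil\ell^{1/20}\rceil$ words and with $\gamma=\ell^{-1/5}$;
\item one application of Lemma \ref{last} with $m=\lceil K^{1-\eps}/\log_2p\rceil$.
\end{enumerate}

Stages (a) and (b) divide the length by $\Pi=(M/2)^t(M'/2)^{t'}$. Let $N=\log_p(L_KK^{-30})$, and choose $t$ so that
\[
2\ell^{10}m\le N/\Pi<M\ell^{10}m .
\]
Let $n_1$ be the largest even integer not exceeding $N/\Pi$. We start from the length $n_1\Pi$, and put $G=p^{n_1\Pi}$ and $Y=p^m$. Both $\Pi$ and $(M/2)^t$ equal $K^{\alpha-1+\eps+o(1)}$, and $\alpha-1+\eps<1/5$. Hence $G$ and $Y$ have the required sizes. Also $\ell^t\le K^{1/A}$.

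A subset of $[0,G)$ with at most $2^{-K/2}G$ points satisfies the size condition with $\rho_0=\frac13K^{1-\alpha}$. Each step in (a) raises $\rho$ to $\ell^{-4}\min(M\rho,M^{-2}\ell^{-4})$. Since
\[
(M\ell^{-4})^t\rho_0\ge K^{\eps-4/A-o(1)}\ge1,
\]
stage (a) reaches $\rho=\ell^{-2A-9}$. In stage (b) we have $\tau=O(\log\ell)$, so each step raises $\rho$ to $\min(\ell^{1/21}\rho,\ell^{-1/4})$. Thus stage (b) reaches $\ell^{-1/4}$, and stage (c) reaches $1-1/\log p$. The total error is at most $2\ell^{-2}$.

A step in (a) uses at most $M^4\ell^{18}$ splittings, and stages (b) and (c) together use $K^{o(1)}$. So the number of composite splittings is at most
\[
K^{4(\alpha-1+\eps)+19/A+o(1)}\le K^{4(\alpha-1)+5\eps}=K^{2-\alpha-2\eps}.
\]
They have type $(n_1\Pi,m,R)$ with $R\le\exp(\ell^{A+2})=Y^{o(1)}$.

For the $i$-th splitting let $P_i$ be any one of its cells. Let $D$ be the set of all differences of two points lying in a common cell. By the definition of a splitting, $|D+D|\le4YR$. This proves (i).

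Extend the partition into cells $G$-periodically to $\Z$. The set $z-P_i$ lies in a translate of $D$, so all cells which meet it lie in one translate of $D+D$. There are therefore at most $4R$ such cells. Let $E$ be as in (iii), and apply the composite family in each interval $[jG,(j+1)G)$. We obtain sets $E_i\subset E$ with
\[
\sup_z|E_i\cap(z-P_i)|\le4Re^m\le Y^{\eta/2},
\]
and the average of $|E\setminus E_i|$ is at most $2\ell^{-2}|E|$.

Finally, apply this to an interval $E$ of $[2^{-K/2}G]$ integers, and delete the indices $i$ for which $|E_i|<|E|/2$. At most the proportion $4\ell^{-2}$ of the indices is deleted, so (iii) holds for the remaining family. Let $i$ be a remaining index and let $I$ be an interval with $|I|\le|E|$. Then
\[
|P_i\cap I|\,|E_i|=\sum_z\big|E_i\cap\big(z-(P_i\cap I)\big)\big|\le2|E|\,Y^{\eta/2}.
\]
This proves (ii).
\end{proof}

\section{A counterexample}
Here we prove Theorem \ref{neg}. Fix a positive integer $J$. If $h$ is a sufficiently large even integer, then
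\[
\log\frac{a_{n+2}}{a_n}\ge\frac{10\log h}h\qquad\text{for }h\le n\le2^{J+2}h .
\]
For $1\le k\le J$ and $0\le i<2^k$ consider the \emph{block of level $k$}
\[
S_{k,i}=\{a_n:\ n\text{ even},\ 0\le n-2^{k+1}h-2ih<h\}.
\]
Each block $S$ has $h/2$ elements. Distinct elements of $S\cup\{0\}$ differ by at least $h^{-1}\min S$. The maxima of all the preceding blocks add up to at most $2h^{-5}\min S$. Consequently, a sum which takes at most one element from each block determines its summands.

Let $E$ be the set of such sums which use exactly $2^{k-1}$ blocks of level $k$, for every $k$. Define $F_k$ in the same way, but with one additional block of level $k$. The sets $F_1,\dots,F_J$ are disjoint, and
\[
|F_k|=\frac{2^{k-1}}{2^{k-1}+1}\cdot\frac h2\,|E|\ge\frac h4\,|E| .
\]
If $x\in F_k$, removing any summand of level $k$ gives a point of $E$. So $x-a_n\in E$ for at least $2^{k-1}$ indices $n\le2^{k+2}h$, and $A^*1_E(x)\ge1/(8h)$. Therefore
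\[
\frac1{8h}\,\Big|\Big\{x:A^*1_E(x)\ge\frac1{8h}\Big\}\Big|\ge\frac J{32}\,\|1_E\|_1 .
\]
Since $J$ is arbitrary, $A^*$ is not of weak type $(1,1)$. \qed

\end{document}
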